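\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,ytableau,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BN}{\mathrm{BN}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\hchi}{\widehat{\chi}}

\title{Castelnuovo numbers in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the degree of the Brill-Noether locus of stable rank two bundles with canonical determinant and $k$ sections on a general curve of genus $g$, for all $g\ge 3$ and all $k$. The formula is a weighted sum over standard Young tableaux of staircase shape. We also find the asymptotics of this degree, uniformly in $k$. When the locus is finite, the number of bundles is asymptotic to $e^{10\pi^2/9}\,2^{2-g}\pi^{2-2g}$ times the number of shifted standard tableaux of staircase shape. The proofs combine intersection theory on the Hecke correspondence with estimates for characters of symmetric groups.
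\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\ge 3$, with canonical bundle $K$. Let $M$ be the moduli space of stable rank two bundles on $C$ with determinant $K$, let $\Mbar$ be its compactification by semistable bundles, and let $\Theta$ be the ample generator of $\operatorname{Pic}\Mbar$. The letter $k$ will always stand for a positive integer, and we put
$$n=\binom{k+1}{2},\qquad \rho=3g-3-n.$$

\begin{defn}
The \emph{rank two Brill-Noether locus} is $\BN^k(C)=\{E\in M: h^0(E)\ge k\}$. Its \emph{degree} is the degree, with respect to $\Theta$, of its closure in $\Mbar$. The empty locus has degree $0$.
\end{defn}

These loci were introduced by Bertram-Feinberg \cite{BF} and Mukai \cite{Muk}, who showed that they are Lagrangian degeneracy loci of expected dimension $\rho$. Teixidor i Bigas \cite{Tei08} proved that on a general curve they have this dimension when nonempty, and are generically reduced (Theorem~\ref{thm:petri}). So if $\rho=0$, a general curve carries finitely many such bundles, and one would like to know how many. For line bundles, the corresponding question is answered by Castelnuovo's formula, and more generally by the formula for the class of $W^r_d$ \cite[Ch.~V, VII]{ACGH}.

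In rank two the answers have been found one case at a time. There is a unique bundle when $(g,k)$ is $(3,3)$, $(6,5)$ or $(8,6)$; see \cite{BF,Muk}. Farkas-Jensen-Payne \cite{FJP} found $3$ bundles for $(g,k)=(13,8)$. Recently Farkas-Verra \cite{FV} found $11$ bundles for $(g,k)=(16,9)$, in the course of proving that $\overline{\mathcal M}_{16}$ is uniruled, and they observe that the numbers then grow very quickly. In this paper we give a formula for the degree for all $g$ and $k$, and we determine its asymptotic behavior. The formula uses the following polynomials.

\begin{defn}\label{def:U}
Let $\delta=(k,k-1,\ldots,1)$ be the staircase Young diagram, which has $n$ boxes. The box in row $i$ and column $j$ has \emph{content} $j-i$ (Figure~\ref{fig:delta}). If $T$ is a standard Young tableau of shape $\delta$, let $c_i(T)$ be the content of the box labeled $i$. Define
$$U_k(x,u)=\sum_{T}\ \sum_{b=0}^{n}\frac{1}{b!\,(n-b)!}\prod_{i=b+1}^{n}\bigl(x-1+u\,c_i(T)\bigr),$$
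and let $U_{k,s}(x)$ be the coefficient of $u^{2s}$ in $U_k(x,u)$.
\end{defn}

\begin{figure}[h]
\ytableausetup{boxsize=.7cm}
\begin{ytableau}
0&1&2&3\\
-1&0&1\\
-2&-1\\
-3
\end{ytableau}
\caption{The diagram $\delta$ for $k=4$, with the content of each box.}\label{fig:delta}
\end{figure}

We write $B_q$ for the Bernoulli numbers and $F^{(m)}$ for the $m$th derivative of a polynomial $F$, with the convention that $F^{(-1)}(x)=\int_0^xF(t)\,dt$.

\begin{thm}\label{thm:main}
Let $C$ be a general curve of genus $g\ge 3$, and suppose $\rho\ge 0$. Then
$$\deg \BN^k(C)=(-1)^g\,2^{\rho+k+2-2g}\,g!\ \sum_{j=0}^{g-1}\frac{B_{2j}}{(2j)!}\,\bigl(x^{\rho}\,U_{k,\,g-1-j}\bigr)^{(2j-1)}(1).$$
When $\rho=0$, this is the number of stable rank two bundles on $C$ with determinant $K$ and $k$ independent sections.
\end{thm}

To evaluate the formula there is no need to list tableaux, since $U_k$ is also a $k\times k$ determinant of Laguerre polynomials (Theorem~\ref{thm:spec}). Small cases are worked out in Example~\ref{ex:small}. Unlike Castelnuovo's formula, this one is a sum with signs, and the size of the answer cannot be read off from it. That is the subject of our second theorem.

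\begin{thm}\label{thm:asymp}
Let $C$ be a general curve of genus $g$, and suppose $\rho\ge0$. Then
$$\deg\BN^k(C)=\left(\exp\left(\frac{10\pi^2}{9}\Bigl(\frac{n}{3g-3}\Bigr)^{2}\right)+o(1)\right)\frac{(3g-3)!}{2^{g-2}\,\pi^{2g-2}}\ \prod_{i=1}^{k}\frac{(i-1)!}{(2i-1)!},$$
where the term $o(1)$ tends to $0$ as $g\to\infty$, uniformly in $k$.
\end{thm}

The product $n!\prod_{i=1}^k (i-1)!/(2i-1)!$ counts the shifted standard tableaux of shape $\delta$. Thus for $\rho=0$ the theorem reads
$$\#\BN^k(C)\ \sim\ \frac{e^{10\pi^2/9}}{2^{g-2}\,\pi^{2g-2}}\cdot\#(\text{shifted standard tableaux of shape }\delta),$$
and in particular $\log\#\BN^k(C)=\frac32 g\log g+O(g)$. The constant $e^{10\pi^2/9}\approx 5.8\cdot10^4$ has no counterpart in rank one. There the Brill-Noether class is a multiple of a power of the theta divisor. Here it has further terms, and the exponential is their combined contribution. As a by-product, $\BN^k(C)$ is nonempty whenever $\rho\ge0$ and $g$ is large. Nonemptiness in smaller ranges is proved in \cite{Tei04,LNP,Zha}.

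The closest earlier work is that of Lange-Newstead-Park \cite{LNP}. Following Mukai \cite[\S7]{Muk}, they replace the singular space $\Mbar$ by the Hecke correspondence, and write the class of the Brill-Noether locus there as a determinant. They then study it modulo $g$, for $g$ prime, by means of Thaddeus's intersection numbers \cite{Tha}. The counts in \cite{FJP,FV} are also made on the Hecke correspondence. We take the determinant and Thaddeus's formula as our starting point.

Our proof expands the determinant in power sums, so that its coefficients become values of the character of $S_n$ indexed by $\delta$. In Section~\ref{sec:hecke} we show that the integral of any product of power sums is a single Bernoulli number times a derivative of a product of linear factors. In Section~\ref{sec:staircase} we add up these integrals in two ways: exactly, by the Cauchy-Binet formula, and asymptotically, with the help of a character bound of F\'eray-\'Sniady \cite{FS}. Only products of disjoint $3$-cycles survive in the limit.

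\section{Preliminaries}

\subsection{Notation}

The following conventions are in force for the rest of the paper.
\begin{eqnarray*}
C && \text{is a general curve of genus $g\ge3$.}\\
D &=& 3g-3 \text{ is the dimension of $M$.}\\
n &=& k(k+1)/2, \text{ and we assume that }\rho=D-n\ge0.\\
B_q && \text{is defined by $z/(e^z-1)=\textstyle\sum_q B_qz^q/q!$, so that $B_q=0$ for $q<0$.}
\end{eqnarray*}
Only even values of $q$ will occur. For even $q\ge2$ we have Euler's formula
\begin{equation}\label{eq:euler}
\frac{B_q}{q!}=(-1)^{q/2+1}\,\frac{2\,\zeta(q)}{(2\pi)^q}.
\end{equation}
A partition $\mu$ is called \emph{odd} if all of its parts are odd. In that case we write
$$s(\mu)=\sum_i\frac{\mu_i-1}{2}.$$
Note that $s(\mu)$ does not change when parts equal to $1$ are appended to $\mu$.

\subsection{The Hecke correspondence}

We give $\BN^k(C)$ its scheme structure as a Lagrangian degeneracy locus.

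\begin{thm}[{\cite[Theorem 1.1]{Tei08}}]\label{thm:petri}
For every semistable rank two bundle $E$ with determinant $K$ on the general curve $C$, the map $\operatorname{Sym}^2H^0(E)\to H^0(\operatorname{Sym}^2E)$ is injective. Consequently $\BN^k(C)$ is empty or of pure dimension $\rho$, and it is smooth away from $\BN^{k+1}(C)$.
\end{thm}

The following setup is taken from \cite[\S2]{LNP}, where the class we call $\theta$ is denoted $h$. Choose a point $p\in C$. Let $N$ be the moduli space of stable rank two bundles with determinant $K(p)$; it is smooth and projective of dimension $D$. Let $\alpha\in H^2(N)$, $\beta\in H^4(N)$ and $\gamma\in H^6(N)$ be the Newstead classes, normalized as in \cite{LNP}.

\begin{thm}[{\cite{Tha}; see also \cite[\S2]{LNP}}]\label{thm:thaddeus}
If $a+2b+3c=D$ and $q=a+c+1-g$, then
$$\int_N\alpha^a\beta^b\gamma^c=(-1)^{g-c}\,2^{2g-2-c}\,\frac{g!\,a!}{(g-c)!}\cdot\frac{(2^q-2)B_q}{q!},$$
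where the right side is $0$ if $q<0$.
\end{thm}

The \emph{Hecke correspondence} $\cH$ parametrizes exact sequences
$$0\to E\to E'\to\mathbb{C}_p\to0,\qquad E'\in N.$$
The map $\pi_1\colon\cH\to N$ remembering $E'$ is a $\PP^1$-bundle. The first Chern class $\theta$ of its tautological quotient line bundle satisfies $\theta^2=\alpha\theta-(\alpha^2-\beta)/4$. Equivalently, the class
$$v=\theta-\alpha/2$$
satisfies $v^2=\beta/4$; it has degree $1$ on the fibers of $\pi_1$.

The bundle $E$ is always semistable, so there is a morphism $\pi_2\colon\cH\to\Mbar$. Over $M$ it is smooth, with fiber $\PP(E_p)$ over $E$. The bundles $E$ form a family $\mathcal E$ on $C\times\cH$, and the restriction of $c_1(\mathcal E)$ to $\{p\}\times\cH$ is $\alpha$. The pullback of $\Theta$ is the inverse determinant of cohomology of $\mathcal E$, so the Riemann-Roch computation in \cite[\S3]{LNP} gives $\pi_2^*\Theta=\theta$.

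Let $\cH^k\subset\cH$ be the locus where $h^0(E)\ge k$. It is the locus where two Lagrangian subbundles of a symplectic bundle meet in dimension at least $k$, and over $M$ it is the scheme-theoretic preimage of $\BN^k(C)$. As a degeneracy locus in a smooth variety, it carries a cycle class $[\cH^k]^{\mathrm{vir}}$ of dimension $\rho+1$. This class restricts to the fundamental class on any open set where $\cH^k$ has that dimension. Define classes in $H^*(\cH,\mathbb Q)$ by $p_1=\theta/2$ and
\begin{equation}\label{eq:p}
p_{2j+1}=\frac{\theta}{2}\Bigl(\frac\beta4\Bigr)^{j}-2j\cdot\frac{\gamma}{8}\Bigl(\frac\beta4\Bigr)^{j-1}\qquad(j\ge1).
\end{equation}

\begin{thm}[{\cite[\S\S3--4]{LNP}, using \cite{Ful}}]\label{thm:class}
In $H^*(\cH,\mathbb Q)$ we have $[\cH^k]^{\mathrm{vir}}=\det(\kappa_{k+1-2i+j})_{1\le i,j\le k}$, where
$$\sum_m\kappa_mz^m=1+\exp\Bigl(2\sum_{m\text{ odd}}\frac{p_mz^m}{m}\Bigr).$$
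In particular $\kappa_0=2$, and $\kappa_m=0$ for $m<0$.
\end{thm}

\subsection{Symmetric functions and characters}\label{ss:sym}

Our reference for this material is \cite[Ch.~7]{Sta}. The power sums $p_m$ and the complete symmetric functions $h_m$ are related by $\sum h_mz^m=\exp(\sum p_mz^m/m)$. The Schur function of the staircase is
\begin{equation}\label{eq:schur}
s_\delta=\det(h_{k+1-2i+j})_{1\le i,j\le k}=\sum_{\mu\vdash n}\frac{\chi(\mu)}{z_\mu}\,p_\mu .
\end{equation}
Here $p_\mu=\prod_i p_{\mu_i}$, the number of permutations of cycle type $\mu$ is $n!/z_\mu$, and $\chi$ is the irreducible character of $S_n$ indexed by $\delta$.

All hook lengths of $\delta$ are odd. By the Murnaghan-Nakayama rule, $\chi(\mu)=0$ unless $\mu$ is odd. Thus \emph{$s_\delta$ is a polynomial in the odd power sums alone}, and \eqref{eq:p} lets us regard it as a class on $\cH$.

Let $f$ be the degree of $\chi$, and put $\hchi=\chi/f$. The hook length formula gives
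\begin{equation}\label{eq:hook}
\frac{n!}{f}=\prod_{i=1}^k(2i-1)!!=2^{k-n}\prod_{i=1}^k\frac{(2i-1)!}{(i-1)!}.
\end{equation}
For $\sigma\in S_n$, let $|\sigma|$ be the least number of transpositions whose product is $\sigma$. If $\sigma$ has odd cycle type $\mu$, then $|\sigma|=2s(\mu)$. We state the next theorem only for the diagram $\delta$, which has $k$ rows and $k$ columns.

\begin{thm}[{\cite[Theorem 1]{FS}}]\label{thm:FS}
There is an absolute constant $a_0>0$ such that for all $k$ and all $\sigma\in S_n$,
$$|\hchi(\sigma)|\le\Bigl(\frac{a_0\max(k,|\sigma|)}{n}\Bigr)^{|\sigma|}.$$
\end{thm}

Since $k^2\le 2n$, it follows that
\begin{equation}\label{eq:bounded}
\hchi(\sigma)=O(n^{-|\sigma|/2})\quad\text{as $k\to\infty$ with $|\sigma|$ bounded.}
\end{equation}

\section{Intersection numbers on the Hecke correspondence}\label{sec:hecke}

For a class $\omega\in H^{2D}(\cH,\mathbb Q)$, define
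$$\langle\omega\rangle=-\int_\cH v\,\omega .$$
In this section we express the degree of $\BN^k(C)$ through this bracket, and then evaluate the bracket on every product of power sums.

\begin{lemma}\label{lem:class}
We have $[\cH^k]^{\mathrm{vir}}=2^ks_\delta$.
\end{lemma}

\begin{proof}
Let $\xi=\sum_{m\text{ odd}}p_mz^m/m$. Then $\frac12\sum\kappa_mz^m=e^{\xi}\cosh\xi$. The logarithm of this series is $\xi+\log\cosh\xi$, and $\log\cosh\xi$ is even in $z$. So the homomorphism $h_m\mapsto\kappa_m/2$ from symmetric functions to $H^*(\cH,\mathbb Q)$ sends the odd power sums to the classes \eqref{eq:p}. Now compare Theorem~\ref{thm:class} with \eqref{eq:schur}.
\end{proof}

\begin{prop}\label{prop:degree}
We have $\deg\BN^k(C)=2^{\rho+k}\,\langle p_1^{\rho}\,s_\delta\rangle$.
\end{prop}

\begin{proof}
We first bound the strictly semistable locus. Put $m=\lceil k/2\rceil$. A strictly semistable bundle in $\Mbar$ is an extension of $K\otimes L^{-1}$ by a line bundle $L$ of degree $g-1$, and these two line bundles have equally many sections. Hence the closed set $\pi_2(\cH^k)$ is contained in $\BN^k(C)\cup Z$, where $Z$ is the image of $W^{m-1}_{g-1}(C)$ in $\Mbar$. By the classical Brill-Noether theorem, $Z$ is empty if $g<m^2$, and otherwise $\dim Z\le g-m^2$.

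We claim that $g-m^2<\rho$ in the latter case; that is, $n-m^2<2g-3$. If $m\ge3$, then $n-m^2\le m^2+m<2m^2-3\le 2g-3$. If $k\le3$, then $n-m^2\le2<2g-3$. If $k=4$, then $n-m^2=6$, while $\rho\ge0$ forces $g\ge5$. This proves the claim.

Now choose $t$ with $t\Theta$ very ample, and intersect $\rho$ general members of $|t\Theta|$. The intersection misses $Z$. By Theorem~\ref{thm:petri}, it meets $\BN^k(C)$ transversely in $t^\rho\deg\BN^k(C)$ smooth points. Over $M$, the scheme $\cH^k$ has the expected dimension $\rho+1$. It follows that
$$\theta^\rho\cdot[\cH^k]^{\mathrm{vir}}=\deg\BN^k(C)\cdot[\Gamma],$$
where $\Gamma=\PP(E_p)$ is the fiber of $\pi_2$ over a stable bundle $E$.

It remains to compute $v\cdot\Gamma$. The restriction of $\mathcal E$ to $C\times\Gamma$ is $E\boxtimes\mathcal O(d)$ for some $d$, so $\alpha\cdot\Gamma=2d$. The kernels of the maps $E_p\to E'_p$ form the tautological subbundle $\mathcal O(d-1)$ of $E_p\otimes\mathcal O(d)$. Restricting the universal exact sequence to $\{p\}\times\Gamma$ identifies this kernel with the quotient line bundle, so $\theta\cdot\Gamma=d-1$. But $\theta$ is pulled back from $\Mbar$, so $d=1$ and $v\cdot\Gamma=-1$. Therefore $\deg\BN^k(C)=\langle\theta^\rho[\cH^k]^{\mathrm{vir}}\rangle$, and we conclude by Lemma~\ref{lem:class} and $\theta=2p_1$.
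\end{proof}

The next formula is an even degree counterpart of Theorem~\ref{thm:thaddeus}, of the kind found by Witten \cite{Wit}. We derive the version that we need.

\begin{lemma}\label{lem:monomial}
If $a+2b+3c=D$ and $q=a+c+1-g$, then
$$\Bigl\langle\Bigl(\frac\theta2\Bigr)^{a}\Bigl(\frac\beta4\Bigr)^{b}\Bigl(-\frac\gamma8\Bigr)^{c}\Bigr\rangle=(-1)^g\,2^{2-2g}\,g!\cdot\frac{B_q}{q!}\cdot\frac{a!}{(g-c)!},$$
where the right side is $0$ if $q<0$.
\end{lemma}

\begin{proof}
Note that $q=2(g-1-b-c)$ is even, and that $q\le a$ because $c\le g-1$. Expand $\theta^a=(\alpha/2+v)^a$ and push forward to $N$, using $v^2=\beta/4$. This gives
$$\langle\theta^a\beta^b\gamma^c\rangle=-2^{-a}\sum_i\binom{a}{2i}\int_N\alpha^{a-2i}\beta^{b+i}\gamma^c .$$
By Theorem~\ref{thm:thaddeus}, the right side equals
$$-(-1)^{g-c}\,2^{2g-2-a-c}\,\frac{g!\,a!}{(g-c)!}\sum_{0\le 2i\le q}\frac{1}{(2i)!}\cdot\frac{(2^{q-2i}-2)B_{q-2i}}{(q-2i)!}.$$
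We have the expansions
$$\sum_{j\text{ even}}(2^j-2)B_j\frac{z^j}{j!}=-\frac{z}{\sinh z},\qquad\sum_{j\text{ even}}2^jB_j\frac{z^j}{j!}=\frac{z\cosh z}{\sinh z}.$$
So the sum over $i$ is $-2^qB_q/q!$, and
$$\langle\theta^a\beta^b\gamma^c\rangle=(-1)^{g-c}\,2^{g-1}\,\frac{g!\,a!}{(g-c)!}\cdot\frac{B_q}{q!}.$$
Multiplying by $(-1)^c2^{-a-2b-3c}=(-1)^c2^{3-3g}$ proves the lemma.
\end{proof}

The index $q$ turns out to be the same for all monomials in a product of power sums, which is what makes these products convenient.

\begin{prop}\label{prop:power}
Let $\mu$ be an odd partition of $D$. Put $q=2g-2-2s(\mu)$ and $F_\mu(x)=\prod_i(x+\mu_i-1)$. If $q\ge0$, then
$$\langle p_\mu\rangle=(-1)^g\,2^{2-2g}\,g!\cdot\frac{B_q}{q!}\cdot F_\mu^{(q-1)}(1).$$
If $q<0$, then $\langle p_\mu\rangle=0$.
\end{prop}

\begin{proof}
Let $s=s(\mu)$, so that $\mu$ has $\ell=D-2s$ parts. Write $F_\mu(x)=\sum_c e_c\,x^{\ell-c}$. At most $s$ parts of $\mu$ exceed $1$, so $e_c=0$ for $c>s$. By \eqref{eq:p},
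$$p_\mu=\sum_{c\le \min(s,\ell)}e_c\Bigl(\frac\theta2\Bigr)^{\ell-c}\Bigl(\frac\beta4\Bigr)^{s-c}\Bigl(-\frac\gamma8\Bigr)^{c}.$$
Apply Lemma~\ref{lem:monomial} to each term, with $a=\ell-c$. Then $a+c+1-g=q$, independently of $c$. Moreover $g-c=a-(q-1)$, so for $q\ge0$ the factor $a!/(g-c)!$ is the value at $1$ of $(x^a)^{(q-1)}$. This includes the case $q=0$, where both equal $1/(a+1)$.
\end{proof}

Taking $\mu=(1^D)$ and using \eqref{eq:euler}, we find
\begin{equation}\label{eq:volume}
\langle p_1^D\rangle=2^{5-4g}\,\frac{\zeta(2g-2)}{\pi^{2g-2}}\,D!\,.
\end{equation}
For an odd partition $\mu$ of $D$, let $r(\mu)=\langle p_\mu\rangle/\langle p_1^D\rangle$.

\begin{cor}\label{cor:ratio}
Let $A=48\pi^2e^2$.
\begin{enumerate}
\item For every odd partition $\mu$ of $D$ we have $|r(\mu)|\le(A/D^2)^{s(\mu)}$.
\item For fixed $s$, we have $D^{2s}\,r(3^s,1^{D-3s})\to(-20\pi^2/3)^s$ as $g\to\infty$.
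\end{enumerate}
\end{cor}

\begin{proof}
Write $s=s(\mu)$ and $q=2g-2-2s$. We may assume $1\le s\le g-1$. By Proposition~\ref{prop:power},
\begin{equation}\label{eq:r}
r(\mu)=\frac{B_q/q!}{B_{2g-2}/(2g-2)!}\cdot\frac{g!}{D!}\,F_\mu^{(q-1)}(1).
\end{equation}

(1) By \eqref{eq:euler} and $B_0=1$, the first factor in \eqref{eq:r} has absolute value at most $2(2\pi)^{2s}$. Since $2j+1\le3^j$, we have $\prod\mu_i\le3^s$. Hence the coefficients of $F_\mu(1+y)=\prod(y+\mu_i)$ are nonnegative and are bounded by those of $3^s(1+y)^{D-2s}$. For $q\ge2$ this gives
$$0\le F_\mu^{(q-1)}(1)\le3^s\,(D-2s)!/g!.$$
For $q=0$ we have $s=D-2s=g-1$, and $0\le F_\mu\le 3^s$ on $[0,1]$. So the same bound holds with an extra factor $s+1$. Finally $D!/(D-2s)!\ge(D/e)^{2s}$, because the geometric mean of the largest $2s$ factors of $D!$ is at least $(D!)^{1/D}\ge D/e$. Altogether,
$$|r(\mu)|\le2(s+1)\,(12\pi^2e^2/D^2)^s\le(A/D^2)^s .$$

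(2) The first factor in \eqref{eq:r} tends to $(-4\pi^2)^s$. Here $F_\mu=x^{D-3s}(x+2)^s$, so
$$D^{2s}\,\frac{g!}{D!}\,F_\mu^{(q-1)}(1)=\sum_{c=0}^s\binom sc2^c\,\frac{g!}{(g-c)!}\cdot\frac{D^{2s}\,(D-2s-c)!}{D!}.$$
Since $g/D\to1/3$, this tends to $\sum_c\binom sc(2/3)^c=(5/3)^s$.
\end{proof}

\section{The staircase Schur function}\label{sec:staircase}

We must now sum the numbers $\langle p_\mu\, p_1^\rho\rangle$ against the coefficients of $s_\delta$. This takes two results about symmetric functions, one for each of our main theorems. They are proved in \S\ref{ss:spec} and \S\ref{ss:char} respectively, and are combined with Section~\ref{sec:hecke} in \S\ref{ss:proofs}.

For $m\ge0$, define
$$L_m(y)=\sum_{b=0}^m\frac{1}{b!\,(m-b)!}\prod_{l=b}^{m-1}(y+lu),$$
and let $L_m=0$ for $m<0$. Up to a change of variables, these are the Laguerre polynomials.

\begin{thm}\label{thm:spec}
The homomorphism $p_m\mapsto(x+m-1)u^{m-1}$ sends $s_\delta$ to
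$$\det\bigl(L_{k+1-2i+j}(x-1)\bigr)_{1\le i,j\le k}=U_k(x,u).$$
Consequently
\begin{equation}\label{eq:Uks}
U_{k,s}(x)=\sum_{\mu}\frac{\chi(\mu)}{z_\mu}\prod_i(x+\mu_i-1),
\end{equation}
where $\mu$ runs over the odd partitions of $n$ with $s(\mu)=s$.
\end{thm}

We claim no originality for Theorem~\ref{thm:spec}. This specialization of $s_\delta$ is, up to normalization, the Umemura polynomial attached to the fifth Painlev\'e equation by Noumi-Yamada \cite{NY}, and its expansion is a variant of Lascoux's binomial formula \cite{Las}. We include a short proof.

For an odd partition $\mu$ of $n$, put
$$w(\mu)=\frac{n!}{z_\mu}\,\hchi(\mu),\qquad\text{and let}\qquad W_s=\sum_{s(\mu)=s}|w(\mu)| .$$

\begin{thm}\label{thm:char}
Let $A$ be as in Corollary~\ref{cor:ratio}.
\begin{enumerate}
\item There are numbers $M_s$, independent of $k$, such that $\sum_sM_s<\infty$ and $A^sW_s\le M_s\,n^{2s}$ for all $k$ and $s$.
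\item Fix $s$ and let $k\to\infty$. Then
$$n^{-2s}\,w(3^s,1^{n-3s})\to\frac{(-1/6)^s}{s!},$$
and the remaining partitions contribute $O(n^{2s-1})$ to $W_s$.
\end{enumerate}
\end{thm}

\subsection{The tableau expansion}\label{ss:spec}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Put $y=x-1$. The homomorphism sends $\sum h_mz^m$ to
$$(1-uz)^{-y/u}\exp\Bigl(\frac{z}{1-uz}\Bigr)=\sum_{b\ge0}\frac{z^b}{b!}(1-uz)^{-y/u-b}=\sum_mL_m(y)z^m .$$
By \eqref{eq:schur}, it therefore sends $s_\delta$ to $\det(L_{a_i+j}(y))$, where $a_i=\delta_i-i=k+1-2i$.

Replacing $y$ by $y-u$ multiplies the generating series by $1-uz$. So adding multiples of earlier columns lets us replace $y$ by $y-(j-1)u$ in column $j$, without changing the determinant. After the substitution $b=t+j$, the $(i,j)$ entry becomes
$$\sum_{t\ge-k}\frac{G(a_i)}{G(t)\,(a_i-t)!}\cdot\frac{1}{(t+j)!},\qquad\text{where }G(t)=\prod_{c=1-k}^{t}(y+cu).$$
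Here $1/m!=0$ for $m<0$. This exhibits our matrix as a product of two matrices, and we apply the Cauchy-Binet formula. Sequences $t_1>\cdots>t_k\ge-k$ correspond to partitions $\nu$ with at most $k$ parts, by $t_i=\nu_i-i$. So the determinant is
$$\sum_\nu\ \prod_{i=1}^k\frac{G(\delta_i-i)}{G(\nu_i-i)}\cdot\det\Bigl(\frac1{(\delta_i-\nu_j-i+j)!}\Bigr)\cdot\det\Bigl(\frac1{(\nu_i-i+j)!}\Bigr).$$

The first determinant vanishes unless $\nu\subseteq\delta$. Suppose $\nu\subseteq\delta$ has $b$ boxes. By Aitken's formula \cite[Corollary 7.16.3]{Sta}, the two determinants are $f^{\delta/\nu}/(n-b)!$ and $f^\nu/b!$, where $f^{\delta/\nu}$ and $f^\nu$ count standard tableaux of the indicated shapes. The remaining factor is the product of $y+cu$ over the contents $c$ of the boxes of $\delta/\nu$. A pair of standard tableaux of shapes $\nu$ and $\delta/\nu$ is the same thing as a standard tableau of shape $\delta$ whose labels $1,\ldots,b$ fill $\nu$. Hence the sum is $U_k(x,u)$.

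Finally, the image of $p_\mu$ for $\mu$ odd is $u^{2s(\mu)}\prod_i(x+\mu_i-1)$. Together with \eqref{eq:schur}, this gives \eqref{eq:Uks}.
\end{proof}

\subsection{Estimates for the staircase character}\label{ss:char}

We begin by counting permutations.

\begin{lemma}\label{lem:count}
Let $1\le s\le n$. Consider the permutations $\sigma\in S_n$ of odd cycle type with $|\sigma|=2s$. At most $\binom{s-1}{l-1}n^{2s+l}/l!$ of them have exactly $l$ nontrivial cycles, and their total number is at most $n^{2s}(2n)^s/s!$.
\end{lemma}

\begin{proof}
Order the $l$ nontrivial cycles, which can be done in $l!$ ways. Their lengths are $2j_1+1,\ldots,2j_l+1$, where $(j_1,\ldots,j_l)$ is one of the $\binom{s-1}{l-1}$ compositions of $s$ into $l$ parts. Their entries can be chosen in at most $n^{2s+l}$ ways. This proves the first bound. The second follows by summing over $l$, since $n^l/l!\le n^s/s!$ for $l\le s\le n$.
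\end{proof}

The next lemma is an instance of the approximate multiplicativity of characters discovered by Biane \cite{Bia}.

\begin{lemma}\label{lem:three}
For fixed $s$ we have $\hchi(3^s,1^{n-3s})=(-2n)^{-s}+O(n^{-s-1})$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Write $\hchi_s$ for this character value. By a classical formula of Frobenius, the sum of all $3$-cycles acts on an irreducible representation of $S_n$ by the scalar $\sum c^2-\binom n2$, where $c$ runs over the contents of the diagram. The $j$th antidiagonal of $\delta$ has contents $j-1,j-3,\ldots,1-j$, whose squares sum to $(j^3-j)/3$. Summing over $j\le k$ gives $\sum c^2=(n^2-n)/3$. So the scalar is $-n(n-1)/6$. There are $n(n-1)(n-2)/3$ three-cycles, and hence
$$\hchi_1=-\frac1{2(n-2)} .$$

Now let $s\ge2$, and let $\sigma$ be a product of $s-1$ disjoint $3$-cycles. Since the sum of all $3$-cycles acts by a scalar, $\hchi_{s-1}\hchi_1$ is the average of $\hchi(\sigma\tau)$ over all $3$-cycles $\tau$.

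Suppose the support of $\tau$ meets that of $\sigma$ in $j\ge1$ points. This happens for a proportion $O(n^{-j})$ of all $\tau$. Write $\tau$ as a product of two transpositions, in such a way that each of the last $3-j$ of them moves a point not moved by $\sigma$ or by an earlier factor. Each such transposition increases the length $|\cdot|$ by one, and any other decreases it by at most one. Thus $|\sigma\tau|\ge 2s-2(j-1)$. By \eqref{eq:bounded}, these $\tau$ contribute $O(n^{-j}\cdot n^{-s+j-1})=O(n^{-s-1})$ to the average.

The other $\tau$ are disjoint from $\sigma$. They contribute $(1+O(1/n))\,\hchi_s$, which is $\hchi_s+O(n^{-s-1})$ by \eqref{eq:bounded}. So $\hchi_s=\hchi_{s-1}\hchi_1+O(n^{-s-1})$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
We start with (2). There are $n!/\bigl((n-3s)!\,3^ss!\bigr)\sim n^{3s}/(3^ss!)$ permutations of type $(3^s,1^{n-3s})$, so the stated limit follows from Lemma~\ref{lem:three}. Every other odd partition with $s(\mu)=s$ has at most $s-1$ parts greater than $1$. By Lemma~\ref{lem:count}, these types account for $O(n^{3s-1})$ permutations, and $\hchi$ is $O(n^{-s})$ on each of them by \eqref{eq:bounded}.

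For (1), we have $W_0=1$, and $W_s=0$ when $2s\ge n$. So assume $1\le s<n/2$. Put $\varepsilon=1/(16e\,a_0^2A)$, with $a_0$ as in Theorem~\ref{thm:FS}. That theorem and Lemma~\ref{lem:count} give
\begin{equation}\label{eq:Ws}
\frac{W_s}{n^{2s}}\le\frac{(2n)^s}{s!}\Bigl(\frac{a_0\max(k,2s)}{n}\Bigr)^{2s}.
\end{equation}

\textit{Case 1: $2s\le k$.} Since $k^2\le2n$, the bound \eqref{eq:Ws} gives $A^sW_s/n^{2s}\le(4a_0^2A)^s/s!$.

\textit{Case 2: $2s>k$ and $s\le\varepsilon n$.} Since $s!\ge(s/e)^s$, the bound \eqref{eq:Ws} gives
$$A^sW_s/n^{2s}\le(8e\,a_0^2A\,s/n)^s\le2^{-s}.$$

\textit{Case 3: $s>\varepsilon n$.} Here \eqref{eq:Ws} is too weak, and we use orthogonality of characters instead. Every hook length of $\delta$ is less than $2k$, so $n!/f\le(2k)^n$. Therefore
$$\sum_{\sigma\in S_n}\hchi(\sigma)^2=\frac{n!}{f^2}\le\frac{(4k^2)^n}{n!}\le(8e)^n\le(8e)^{s/\varepsilon}.$$
The number $W_s$ is the sum of $|\hchi(\sigma)|$ over the permutations counted in Lemma~\ref{lem:count}. By the Cauchy-Schwarz inequality, and because $n\ge2$,
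$$W_s^2\le(8e)^{s/\varepsilon}\cdot\frac{n^{2s}(2n)^s}{s!}\le(8e)^{s/\varepsilon}\cdot\frac{n^{4s}}{s!}.$$

In all cases we may therefore take
$$M_s=\frac{(4a_0^2A)^s}{s!}+2^{-s}+\frac{\bigl(A\,(8e)^{1/(2\varepsilon)}\bigr)^s}{\sqrt{s!}},$$
which is summable and does not depend on $k$.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofs}

By Proposition~\ref{prop:degree} and \eqref{eq:schur},
\begin{equation}\label{eq:sum}
\deg\BN^k(C)=2^{\rho+k}\sum_\mu\frac{\chi(\mu)}{z_\mu}\,\langle p_{\mu\cup1^\rho}\rangle,
\end{equation}
where $\mu$ runs over the odd partitions of $n$, and $\mu\cup1^\rho$ is the partition of $D$ obtained by appending $\rho$ parts equal to $1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $F_{\mu\cup1^\rho}=x^\rho\prod_i(x+\mu_i-1)$. Apply Proposition~\ref{prop:power} to each term of \eqref{eq:sum}. The terms with $s(\mu)\ge g$ vanish. For $0\le j\le g-1$, equation \eqref{eq:Uks} shows that the terms with $s(\mu)=g-1-j$ add up to
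$$2^{\rho+k}\,(-1)^g\,2^{2-2g}\,g!\,\frac{B_{2j}}{(2j)!}\,\bigl(x^\rho U_{k,g-1-j}\bigr)^{(2j-1)}(1).$$
This proves the formula. If $\rho=0$, then $\BN^k(C)$ is finite and reduced by Theorem~\ref{thm:petri}, so its degree is its cardinality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
By \eqref{eq:hook} and \eqref{eq:volume}, the term $\mu=(1^n)$ of \eqref{eq:sum} equals
$$\Lambda=\zeta(2g-2)\,\frac{D!}{2^{g-2}\,\pi^{2g-2}}\prod_{i=1}^k\frac{(i-1)!}{(2i-1)!}.$$
Dividing \eqref{eq:sum} by this term gives
$$\frac{\deg\BN^k(C)}{\Lambda}=\sum_{s\ge0}R_s,\qquad R_s=\sum_{s(\mu)=s}w(\mu)\,r(\mu\cup1^\rho).$$
Since $\zeta(2g-2)\to1$, we must show that $\sum_s R_s-\exp\bigl(\frac{10\pi^2}9(n/D)^2\bigr)$ tends to $0$ along every sequence of pairs $(g,k)$ with $g\to\infty$ and $\rho\ge0$. By compactness, it is enough to consider sequences along which $n/D$ has a limit $\lambda\in[0,1]$.

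Corollary~\ref{cor:ratio}(1) and Theorem~\ref{thm:char}(1) give
\begin{equation}\label{eq:dom}
|R_s|\le W_s\,(A/D^2)^s\le M_s\,(n/D)^{2s}\le M_s .
\end{equation}
By dominated convergence, it therefore suffices to prove that for each fixed $s$,
$$R_s\to\frac1{s!}\Bigl(\frac{10\pi^2}{9}\lambda^2\Bigr)^s .$$
This is clear for $s=0$, and it follows from \eqref{eq:dom} if $\lambda=0$. If $\lambda>0$, then $k\to\infty$. By Theorem~\ref{thm:char}(2) and Corollary~\ref{cor:ratio}(1), the partitions other than $(3^s,1^{n-3s})$ contribute $O(1/n)$ to $R_s$. By Theorem~\ref{thm:char}(2) and Corollary~\ref{cor:ratio}(2), the contribution of $(3^s,1^{n-3s})$ tends to
$$\lambda^{2s}\cdot\frac{(-1/6)^s}{s!}\cdot\Bigl(-\frac{20\pi^2}3\Bigr)^s=\frac1{s!}\Bigl(\frac{10\pi^2}{9}\lambda^2\Bigr)^s,$$
as required.
\end{proof}

\begin{example}\label{ex:small}
For $k=3$ and $k=4$ one finds
\begin{align*}
45\,U_3&=x^6-5x^3(x+2)u^2+4(x-1)(x+5)u^4,\\
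4725\,U_4&=x^{10}-15x^7(x+2)u^2+63x^5(x+4)u^4\\
&\qquad-(85x^4+510x^3-420x^2+1400x)u^6+36(x-1)(x+9)u^8 .
\end{align*}
Listing the nonzero terms of Theorem~\ref{thm:main} by decreasing $j$, we obtain the following degrees.
\begin{align*}
(g,k)=(3,3):&\qquad -\tfrac{3}{45}\bigl(-\tfrac16-\tfrac{25}6-\tfrac{32}3\bigr)=1,\\
(g,k)=(4,3):&\qquad \tfrac{24}{45}\bigl(\tfrac12+\tfrac{25}8+2\bigr)=3,\\
(g,k)=(5,4):&\qquad -\tfrac{30}{4725}\bigl(-\tfrac{33}{10}-30-\tfrac{1029}{10}-465-\tfrac{144}5\bigr)=4 .
\end{align*}
These agree with the known descriptions of the three loci as a point, a cubic threefold and a Veronese surface \cite{OPP}.
\end{example}

\begin{remark}
Proposition~\ref{prop:power} also applies to Mukai's loci of type II. For instance, the class in \cite[Proposition 7.7]{Muk} is $s_{(3,2,1)}$ with each $p_m$ replaced by $2p_m$. For $g=4,5,6$, Proposition~\ref{prop:power} gives it the degrees $6$, $256$ and $28640$, in agreement with \cite[Example 7.8]{Muk}.
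\end{remark}

\end{document}
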